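\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Undecidability of the small data problem]{Undecidability of the small data problem for Klein-Gordon systems in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Small localized solutions of quadratic Klein-Gordon systems are global in three space dimensions. We show that in two dimensions no algorithm can tell which systems have this property. For every recursively enumerable set $S$ of integers we construct a semilinear quadratic system, depending affinely on a parameter $\lambda$, whose small solutions are all global if $\lambda\notin S$, and which has arbitrarily small solutions blowing up in finite time if $\lambda\in S$. The same holds for semilinear wave systems in three dimensions, so the null condition cannot be refined into a decidable necessary and sufficient condition. The main ingredients are a resonant system whose \emph{time averages} test a Diophantine equation, and an \emph{adiabatic} estimate that is uniform over all initial data.
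\end{abstract}

\maketitle

\section{Introduction}

This paper is about small solutions of Klein-Gordon systems
\begin{equation}\label{general}
(\partial_t^2-c_\alpha^2\Delta+b_\alpha^2)U_\alpha=\mathcal Q_\alpha(U,\partial U,\partial^2U),\qquad 1\le\alpha\le d,
\end{equation}
with positive speeds and masses and quadratic nonlinearities. For initial data $(g,h)=(U,\partial_tU)|_{t=0}$, put
\[
\|(g,h)\|_N=\sum_{|a|\le N}\|\jp{x}^N\partial^a(g,h)\|_{L^2}.
\]
We call a system \emph{stable} if, for some $N$ and $\eps_0>0$, all Schwartz data with $\|(g,h)\|_N\le\eps_0$ give a smooth solution for all $t\ge0$. The basic problem of the subject is to determine which systems are stable.

In three dimensions the answer is complete. Klainerman \cite{Kl85} and Shatah \cite{Sh} treated a single equation, and Germain \cite{G} and Ionescu-Pausader \cite{IP} treated several speeds under restrictions on the parameters. Deng \cite{D} then proved stability for all speeds and masses, assuming only a symmetric form of the quasilinear terms. He noted that no theorem of this generality should be expected in two dimensions, and predicted blowup for special parameters.

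In two dimensions quadratic terms are critical. A single equation is stable \cite{OTT}, and so are systems with one speed and nonresonant masses \cite{Su,DFX}. For resonant masses, stability has been proved under null conditions and related structural conditions by Delort-Fang-Xue \cite{DFX}, Kawahara-Sunagawa \cite{KS} and Katayama-Ozawa-Sunagawa \cite{KOS}. (Some of these results concern compactly supported data.) With several speeds, Deng-Ionescu-Pausader \cite{DIP} treated the Euler-Maxwell system. Zhu treated semilinear systems under two nondegeneracy conditions \cite{Z1}, and presented a blowup example when one of them fails \cite{Z2}.

Wave systems in three dimensions have a parallel history. Blowup occurs in general \cite{J}, and the null condition of Klainerman \cite{Kl86} and Christodoulou \cite{Ch} prevents it. Since Lindblad and Rodnianski introduced the weak null condition \cite{LR}, many larger stable classes have been found; see \cite{Al,KMS,Ke}.

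In both settings one would like to end with a condition that is necessary as well as sufficient. We prove that no such condition can be checked by an algorithm. Recall that a set is recursively enumerable if some program lists its elements, and write $\Box=\partial_t^2-\Delta$.

\begin{theorem}\label{main}
Let $S\subset\Z$ be recursively enumerable. From a program listing $S$ one can compute positive integers $d,b_1,\dots,b_d$ and quadratic forms $\mathcal Q_\alpha,\mathcal Q'_\alpha$ with integer coefficients, such that the system
\begin{equation}\label{family}
(\Box+b_\alpha^2)U_\alpha=(\mathcal Q_\alpha+\lambda\mathcal Q'_\alpha)(U,\partial_tU),\qquad x\in\R^2,\quad 1\le\alpha\le d,
\end{equation}
has the following properties for $\lambda\in\R$.
\begin{enumerate}
\item If $\lambda\notin S$, it is stable. More precisely, there are $N_0$ and $\eps_0>0$ such that Schwartz data with $\|(g,h)\|_{N_0}=\eps\le\eps_0$ give a global smooth solution, with $\|U(t)\|_{L^\infty}\lesssim\eps\jp{t}^{-99/100}$.
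\item If $\lambda\in S$, every neighborhood of zero in the Schwartz space contains a nonempty open set of data whose solutions blow up in finite time. In particular, there are arbitrarily small such data in $C_c^\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{wave}
Let $S$ be as above. One can compute polynomial maps $F,F'$ with integer coefficients, all of whose monomials are quadratic except for one quartic monomial, such that
\[
\Box U=(F+\lambda F')(\partial_tU),\qquad x\in\R^3,
\]
is stable if $\lambda\notin S$, and has the blowup property (2) if $\lambda\in S$.
\end{theorem}

\begin{corollary}
The following statements hold both for semilinear quadratic Klein-Gordon systems on $\R^{1+2}$ and for semilinear wave systems on $\R^{1+3}$.
\begin{enumerate}
\item No algorithm decides whether a system with integer coefficients is stable, even for a suitable fixed linear part.
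\item For a suitable fixed linear part, the set of stable nonlinearities is not semialgebraic.
\item One can write down a system that is stable if and only if ZFC is consistent, and another that is stable if and only if the Riemann hypothesis holds.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1) take $S$ to be the halting set. For (2) take $S=\Z$, and recall that a semialgebraic subset of a line has finitely many components. Each statement in (3) is equivalent to the emptiness of a recursively enumerable set \cite{DMR}. Let $S=\emptyset$ if that set is empty and $S=\Z$ otherwise, and take $\lambda=0$.
\end{proof}

\begin{remark}
Our systems have many components and are designed for the purpose. The theorems do not exclude sharp criteria for special classes, such as Hamiltonian systems or systems with few components.

Undecidability is known for the behavior of a prescribed orbit of a polynomial ODE \cite{GBC}, of a potential well or nonlinear wave equation \cite{T2}, and of an Euler flow \cite{CMPP}. Stability is a property of all small data at once, and is closer in spirit to Arnold's question on the stability of equilibria \cite{Ar}. We know of no earlier undecidability theorem for small data global existence.
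\end{remark}

\subsection{Notations and choice of parameters}
We fix $\delta=1/100$. Constants may depend on the system, and hence on $\lambda$. Hermitian products are linear in the first factor. Until Section \ref{secwave} we have $x\in\R^2$, and $\Gamma$ denotes one of the fields
\[
\partial_t,\quad\partial_i,\quad\Omega_{0i}=t\partial_i+x_i\partial_t,\quad\Omega_{12}=x_1\partial_2-x_2\partial_1.
\]
We write $\Gamma^I$ for a product of $|I|$ such fields, and $|u|_N=\sum_{|I|\le N}|\Gamma^Iu|$. When only the fields $\Omega$ are allowed, we write $\Omega^I$ and $|u|'_N$.

\subsection{Description of the methods}

\subsubsection{The resonant system}
Along timelike rays, the amplitudes of a solution approximately solve a quadratic ODE in logarithmic time $s$. This reduction goes back to Klainerman \cite{Kl85}, and we use it in the manner of \cite{DFX,KS}. We design the ODE first, as in Tao's quadratic circuits \cite{T1}. Simulating a computation along one orbit would not suffice, because the initial data could be placed directly in the halting state. Nor can wrong data simply be damped out, because these ODEs preserve volume.

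\subsubsection{Time averages and integers}
The integers enter through the sine function, as in Richardson's theorem \cite{Ri}. The average of a rotating matrix over a time interval carries a factor $\sin\theta/\theta$. Using this, we build a variable $r$ which, when $\lambda\notin S$, drifts at a definite speed for all suitably normalized data. When $\lambda\in S$, it can return to its starting point after an arbitrarily long time.

\subsubsection{Adiabatic protection}
A growing variable $\ell$ is coupled to a vector $w$ that rotates with frequency $|r|$. If $r$ drifts, the coupling is adiabatic and $w$ stays small. If $r$ returns to zero, a Landau-Zener transition moves a fixed fraction of $\ell$ into $w$. The coefficient $r$ is unbounded, so we realize these couplings by terms that cancel exactly in the energy identity of the PDE.

\subsubsection{Amplification and blowup}
The vector $w$ sets the growth exponent of a linear field $q$, and $q$ forces the scalar equation $(\Box+1)v=v^2+|q|^2$. This is the only equation that is nonlinear in its own unknown. A triangular structure was also used by Ozawa-Sunagawa \cite{OS} to obtain blowup for a Schr\"odinger system.

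\subsubsection{Plan of this paper}
Section \ref{secnorms} contains the linear estimates and the reduction along rays. In Section \ref{secsystem} we define the system and state the main ODE result, Proposition \ref{ode}. Sections \ref{secglobal} and \ref{secblow} deduce the two parts of Theorem \ref{main} from it. We prove Proposition \ref{ode} in Section \ref{secode}, and Theorem \ref{wave} in Section \ref{secwave}.

\section{Norms and basic estimates}\label{secnorms}

\subsection{Energy and decay}
Let $\mu=1+(|x|-t)_+^2$, and define
\[
[u]_{N,\kappa}=\sup_{t\ge0}\jp{t}^{-\kappa}\Big(\big\|\mu|u|_N\big\|_{L^2_x}+\big\|\jp{t+|x|}|u|_N\big\|_{L^\infty_x}\Big).
\]
We use the following consequence of Georgiev's decay estimate \cite{Ge}. For $b,\kappa>0$,
\begin{multline}\label{georgiev}
\jp{t}^{-\kappa}\jp{t+|x|}|u(t,x)|\lesssim\big\|\jp{x}^2|u|_5(0)\big\|_{L^2}\\
+\sup_{0\le t'\le t}\jp{t'}^{-\kappa}\big\|\jp{t'+|x|}\,|(\Box+b^2)u|_4(t')\big\|_{L^2}.
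\end{multline}

\begin{proposition}\label{linear}
Let $\mathbf b$ be a positive diagonal matrix, and let $u$ be Schwartz in $x$ and solve
\[
(\Box+\mathbf b^2)u=V\partial_tu+F,\qquad \tfrac12(V+V^T)\le\frac K{1+t},\qquad K\ge0.
\]
Given $N$ and $\kappa>0$, put $\kappa'=\kappa/(N+7)$. Suppose that $|V|_{N+5}\le C_0\jp{t}^{\kappa'}\jp{t+|x|}^{-1}$ and
\[
\big\|\jp{x}^2|u|_{N+5}(0)\big\|_{L^2}+\sup_t\jp{t}^{-2\kappa'}\big\|\mu\jp{t+|x|}|F|_{N+5}\big\|_{L^2}\le\eps.
\]
Then $[u]_{N,K+\kappa}\le C\eps$, where $C$ depends only on $\mathbf b,N,\kappa,K,C_0$.
\end{proposition}

\begin{proof}
The fields $\Gamma$ commute with $\Box$, and $[\Gamma,\partial]$ is a combination of derivatives. Hence
\begin{equation}\label{commute}
(\Box+\mathbf b^2)\Gamma^Iu=V\partial_t\Gamma^Iu+O\Big(|V|_{|I|}\sum_{|J|<|I|}|\partial\Gamma^Ju|\Big)+\Gamma^IF.
\end{equation}
Let $\mathcal E_k^2=\sum_{|I|=k}\int\mu^2(|\partial\Gamma^Iu|^2+|\mathbf b\Gamma^Iu|^2)\,dx$. Since $\mu$ is a nondecreasing function of $|x|-t$, its derivatives contribute a nonpositive term to the energy identity. For $k\le N+4$ we obtain
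\begin{equation}\label{energy}
\partial_t\mathcal E_k\le\frac K{1+t}\mathcal E_k+C\jp{t}^{\kappa'-1}\sum_{j<k}\mathcal E_j+C\big\|\mu|F|_k\big\|_{L^2}.
\end{equation}
By induction, $\mathcal E_k\lesssim\eps\jp{t}^{K+(k+2)\kappa'}$. Therefore
\[
\big\|\jp{t+|x|}\,|V\partial_tu+F|_{N+4}\big\|_{L^2}\lesssim\eps\jp{t}^{K+\kappa},
\]
and (\ref{georgiev}) gives the pointwise bound.
\end{proof}

The next lemma is the familiar improvement near and outside the light cone. It also holds on finite time intervals.

\begin{lemma}\label{outside}
If $[u]_{N+2,\delta}\le\eps$ and $|(\Box+b^2)u|_N\le\eps\jp{t}^{2\delta-2}$, then $|u|_N\lesssim\eps\jp{t+|x|}^{-1}$ for $|x|\ge t-1$.
\end{lemma}

\begin{proof}
We may take $N=0$ and $t\ge1$. If $|x|\ge t+t^{3/4}$, then $\mu\gtrsim\jp{t+|x|}^{3/2}$, and we use the Sobolev inequality on unit discs. Otherwise, the identity $t\partial_i=\Omega_{0i}-x_i\partial_t$ gives
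\[
\Box u=(1-|x|^2/t^2)\partial_t^2u+O(t^{-1}|u|_2).
\]
Thus $b^2|u|\lesssim t^{-1/4}|u|_2+|(\Box+b^2)u|\lesssim\eps t^{-1}$.
\end{proof}

\subsection{Amplitudes along rays}
Inside the light cone write $(t,x)=\rho y$, where $\rho=\sqrt{t^2-|x|^2}$ and $y$ lies on the unit hyperboloid $\mathbb H$. Let $s=\log\rho$, and let $o=(1,0,0)\in\mathbb H$. We work in
\[
\mathcal R=\{\rho^2\ge t>0\}=\{s\ge s_0(y)\},\qquad s_0(y)=\log y^0.
\]
The boundary and the complement of $\mathcal R$ lie in $\{|x|\ge t-1\}$. For a real function $u$ of mass $b$, define its amplitude
\[
\zeta=\zeta[u]=\tfrac12y^0e^{-ib\rho}(b-i\partial_\rho)(\rho u).
\]
We have $\Box=\partial_\rho^2+2\rho^{-1}\partial_\rho-\rho^{-2}(\Omega_{01}^2+\Omega_{02}^2-\Omega_{12}^2)$ and $\partial_t=y^0\partial_\rho-\rho^{-1}\sum_i y^i\Omega_{0i}$. These give
\begin{equation}\label{amp}
\begin{aligned}
b\,t\,u&=\zeta e^{ib\rho}+\bar\zeta e^{-ib\rho},\\
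\rho\,\partial_tu&=i(\zeta e^{ib\rho}-\bar\zeta e^{-ib\rho})+O(y^0|u|'_1),\\
\partial_s\zeta&=-\tfrac i2e^{-ib\rho}\,t\rho\,(\Box+b^2)u+O(y^0|u|'_2).
\end{aligned}
\end{equation}
In particular $t|u|\lesssim|\zeta|\lesssim t|u|_1$ in $\mathcal R$.

For $f\in C_c^\infty(\mathbb H)$, the free wave $2\operatorname{Re}\int_{\mathbb H}e^{ib(tk^0-x\cdot k)}f(k)\,d\mathrm{vol}(k)$ has Schwartz data. By stationary phase, its amplitude tends to $2\pi iy^0f(y)$ as $s\to\infty$. So every function in $C_c^\infty(\mathbb H)$ is the limiting amplitude of a free wave.

\begin{definition}\label{cascade}
Assign a positive integer mass $b_\alpha$ to each complex variable $z_\alpha$. A \emph{resonant system} is an ODE
\begin{equation}\label{res}
\dot z_\alpha=\mathcal P_\alpha(z)=\sum_{\beta,\gamma}c_{\alpha\beta\gamma}\,z_\beta^\#z_\gamma,\qquad c_{\alpha\beta\gamma}\in\R,
\end{equation}
in each term of which either $b_\alpha=b_\gamma+b_\beta$ and $z_\beta^\#=z_\beta$, or $b_\alpha=b_\gamma-b_\beta$ and $z_\beta^\#=\bar z_\beta$. Its \emph{lift} is the real system
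\begin{equation}\label{lift}
(\Box+b_\alpha^2)u_\alpha=\sum_{\beta,\gamma}2b_\beta c_{\alpha\beta\gamma}\,u_\beta\partial_tu_\gamma.
\end{equation}
We call (\ref{res}) a \emph{cascade} if the variables are divided into levels $0,1,2,3$ so that, in each term, $\beta$ has lower level than $\alpha$ and $\gamma$ has level at most that of $\alpha$, and if $c_{\alpha\beta\gamma}=-c_{\gamma\beta\alpha}$ whenever $\alpha$ and $\gamma$ have the same level.
\end{definition}

In a cascade the variables of level $k$ solve a linear equation
\begin{equation}\label{level}
\dot z_{(k)}=H_k(z_{(<k)})z_{(k)}+f_k(z_{(<k)})
\end{equation}
with $H_k$ skew-Hermitian. Those of level $0$ are constant. In the lift, each level solves an equation as in Proposition \ref{linear} with $V$ antisymmetric.

\begin{proposition}\label{shadow}
For the lift of a cascade, all Schwartz data give global solutions, and $[u]_{N,\kappa}<\infty$ for all $N$ and $\kappa>0$. Given $N$ and $\kappa$, there is $N'$ such that the following hold when $\eps=\|(g,h)\|_{N'}\le1$.
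\begin{enumerate}
\item We have $[u]_{N,\kappa}\lesssim\eps$, and $|u|_1\lesssim\eps\jp{t}^{-1}$ for $|x|\ge t-1$.
\item For each $y$ there is an exact solution $z(\cdot,y)$ of (\ref{res}) with
\[
|z(s_0(y),y)|\lesssim\eps,\qquad|\zeta[u]-z|\lesssim\eps\rho^{-1/2}\quad\text{in }\mathcal R.
\]
\item Fix $\chi_\alpha\in C_c^\infty(\mathbb H)$ with $\chi_\alpha(o)=1$. For a complex vector $a$, take the data of the free waves with limiting amplitudes $a_\alpha\chi_\alpha$. Then every sufficiently small vector $z^*$ equals $z(0,o)$ for some $a$ with $|a|\le2|z^*|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition \ref{linear} with $K=0$ to one level after another. The initial values of $\Gamma^Iu$ are computed from the equation, and are controlled by finitely many Schwartz seminorms of the data. Together with Lemma \ref{outside}, this gives the first assertion and (1).

For (2), note that $|\zeta|\lesssim\eps t^\delta$ in $\mathcal R$, and $|\zeta|\lesssim\eps$ on its boundary. By (\ref{amp}),
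\[
\partial_s\zeta_\alpha=e^{-ib_\alpha\rho}\sum c_{\alpha\beta\gamma}(\zeta_\beta e^{ib_\beta\rho}+\bar\zeta_\beta e^{-ib_\beta\rho})(\zeta_\gamma e^{ib_\gamma\rho}-\bar\zeta_\gamma e^{-ib_\gamma\rho})+O(\eps t^{2\delta}\rho^{-1}).
\]
The nonoscillating terms add up to $\mathcal P_\alpha(\zeta)$. The others have the form $e^{im\rho}P_m(\zeta)$, with $P_m$ quadratic and $m$ a nonzero integer. Put $\tilde\zeta=\zeta-\sum_m(im\rho)^{-1}e^{im\rho}P_m(\zeta)$. Since $t\le\rho^2$,
\[
|\tilde\zeta-\zeta|+|\partial_s\tilde\zeta-\mathcal P(\tilde\zeta)|\lesssim\eps\rho^{6\delta-1}.
\]
We now construct $z_{(k)}$ inductively, with $|\tilde\zeta_{(k)}-z_{(k)}|\lesssim\eps\rho^{(6+2k)\delta-1}$. If this is done for the lower levels, then $\tilde\zeta_{(k)}$ solves (\ref{level}) with an added error $e_k=O(\eps\rho^{(6+2k)\delta-1})$. Let $\mathcal T_k$ be the unitary propagator of $H_k(z_{(<k)})$. Then
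\begin{equation}\label{correction}
z_{(k)}(s)=\tilde\zeta_{(k)}(s)+\int_s^\infty\mathcal T_k(s,s')e_k(s')\,ds'
\end{equation}
has the required properties.

For (3), let $u^a$ be the free wave. Proposition \ref{linear} with $V=0$ gives $[u-u^a]_{1,\delta}\lesssim|a|^2$. On the ray $y=o$ we have $\rho=t$, and therefore
\[
z(s,o)=a+O(|a|t^{-1/2}+|a|^2t^\delta),\qquad z(s,o)=z(0,o)+O(|a|^2t^{2\delta}).
\]
The second relation comes from integrating (\ref{res}). Taking $t=1/|a|$, we get $z(0,o)=a+O(|a|^{3/2})$. By (\ref{correction}) and dominated convergence, $z(0,o)$ is continuous in $a$. Brouwer's theorem now gives (3).
\end{proof}

\section{Proof of Theorem \ref{main}: Reduction to an ODE}\label{secsystem}

\subsection{The Diophantine equations}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{M}, $S$ is the set of first coordinates of the integer zeros of a computable integer polynomial. Introducing new unknowns for products, we replace this polynomial by a finite system $P_l(k_1,\dots,k_J)=0$, $l\ge1$, of degree at most two. Define the quadratic forms
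\[
G_0(X)=X_0\big(X_1-(2\lambda+1)X_0\big),\qquad G_l(X)=4X_0^2P_l\Big(\frac{X_1-X_0}{2X_0},\dots,\frac{X_J-X_0}{2X_0}\Big).
\]
Let $\mathcal N$ be the set of vectors $n=(n_0,\dots,n_J)$ of odd integers with $|n_0|=1$. The forms $G_l$ have a common zero in $\mathcal N$ exactly when $\lambda\in S$. Their values on $\mathcal N$ lie in $\Z\cup(\Z-2\lambda)$, so
\begin{equation}\label{gap}
\lambda\notin S\quad\Longrightarrow\quad\inf_{n\in\mathcal N}\max_l|G_l(n)|>0.
\end{equation}

\subsection{The cascade}
Below, $0\le j\le J$.

\emph{Level 0.} The constants are $\nu,X_*,X_j,Y_j,W$ of mass $1$, $p_j$ of mass $2$, and $\tilde\nu,\tilde Y_j,\tilde W$ of mass $3$.

\emph{Level 1.} The variables are $2\times2$ matrices $A_j,B_j$, whose first rows have mass $1$ and whose second rows have mass $3$. They solve
\[
\dot A_j=\begin{pmatrix}0&-\bar p_j\\p_j&0\end{pmatrix}A_j,\qquad\dot B_j=2\begin{pmatrix}0&-\bar p_j\\p_j&0\end{pmatrix}B_j.
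\]

\emph{Level 2.} The variable is a vector $r\in\C^m$. The components of $\dot r$ are the following expressions, each of which has mass $2$ or $4$:
\begin{enumerate}
\item[(a)] $\bar X\tilde\nu-\nu X$, for $X\in\{\nu,X_*,X_0,\dots,X_J\}$;
\item[(b)] $X_0^2+X_*^2-4\nu^2$,\quad $\nu W-\nu^2-\sum_jX_j^2$,\quad and all $G_l(X)$;
\item[(c)] $\nu\tilde W-\tilde\nu W$,\quad $\nu Y_j-X_jW$,\quad $\nu\tilde Y_j-X_j\tilde W$;
\item[(d)] $\det A_j-Y_j\tilde Y_j$,\quad $\det B_j-Y_j\tilde Y_j$;
\item[(e)] the entries of $\nu\big(A_j-\operatorname{diag}(W,\tilde W)\big)$ and of $\nu B_j$.
\end{enumerate}
The expressions (a)--(d) are constant in time.

\emph{Level 3.} Let $\mathcal F$ be the exterior algebra of $\C^m$, with its standard Hermitian structure and with unit $\one$. Define
\[
E(r)=(r\wedge\cdot)-(r\wedge\cdot)^*.
\]
Then $E(r)^*=-E(r)$ and $E(r)^2=-|r|^2$. The variables are $\ell\in\C$, of mass $2$, and $w\in\mathcal F$. For $I\subset\{1,\dots,m\}$, the mass of $w_I$ is $3$ plus the masses of the $r_k$ with $k\in I$. The equations are
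\begin{equation}\label{detector}
\dot\ell=\nu^2-\bar\nu\jp{w,\one},\qquad\dot w=E(r)w+\nu\ell\,\one.
\end{equation}

This is a cascade in the sense of Definition \ref{cascade}. Let $\mathcal O$ be the open set of states $z$ with $p_0W\sum_jX_j^2\ne0$.

\begin{proposition}\label{ode}
The solutions of this cascade have the following properties.
\begin{enumerate}
\item If $\lambda\notin S$, then $|w(s)|\le C|z(0)|$ for all solutions and all $s\ge0$.
\item For any $\lambda$, $\sup_{s\ge0}|w(s)|$ is bounded uniformly for $z(0)$ in a compact subset of $\mathcal O$.
\item If $\lambda\in S$, every neighborhood of zero contains a nonempty open set $\mathcal U\subset\mathcal O$ with the following property. There are $s_1$ and an $\mathcal F$-valued function $\omega$, smooth in $s\ge s_1$ and $z(0)\in\mathcal U$, such that
\begin{equation}\label{large}
|\omega|\ge100,\qquad|w-\omega|+|\dot\omega-E(r)\omega|\le\delta.
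\end{equation}
\end{enumerate}
\end{proposition}

\subsection{The full system}
Let $\phi=(\phi_0,\phi')\in\C\times\mathcal F$. Give $\phi_0$ mass $1$, and give $\phi'_I$ the mass of $w_I$ plus $1$. Append to the cascade the resonant equation
\begin{equation}\label{amplifier}
\dot\phi=\mathcal L(z)\phi:=\big(\jp{\phi',w},\ E(r)\phi'+\phi_0w\big).
\end{equation}
Its lift, with $r$ and $w$ in the role of $z_\beta$, is an equation
\begin{equation}\label{qeq}
(\Box+\mathbf b^2)q=V(u)\partial_tq.
\end{equation}
Here $V$ is linear in $u$. Its symmetric part involves only the fields $u_w$ that correspond to $w$.

The system (\ref{family}), for $U=(u,q,v)$, consists of the lift of the cascade, equation (\ref{qeq}), and
\begin{equation}\label{veq}
(\Box+1)v=v^2+|q|^2.
\end{equation}
The parameter $\lambda$ enters only through $G_0$. For Schwartz data, $u$ and $q$ are found by solving linear equations. They are therefore global and Schwartz in $x$, and they depend continuously on the data on bounded time intervals. The function $v$ exists as long as it stays bounded.

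\section{Global existence}\label{secglobal}

Let $\lambda\notin S$, let $N_0$ be large, and let $\eps$ be small. By Propositions \ref{shadow} and \ref{ode}(1), we have $|u_w|\lesssim\eps\jp{t}^{-1}$ both inside and outside $\mathcal R$. So Proposition \ref{linear} applies to (\ref{qeq}) with $K=\kappa=\delta/4$, and gives
\[
[q]_{21,\delta/2}\lesssim\eps,\qquad|(\Box+\mathbf b^2)q|_{20}\lesssim\eps\jp{t}^{2\delta-2}.
\]

Assume that on some interval $[0,T]$
\begin{equation}\label{boot}
|v|_{10}\le\eps^{1/2}\jp{t+|x|}^{-1}.
\end{equation}
The energy $\mathcal E=\sum_{k\le20}\mathcal E_k$ of $v$ satisfies $\partial_t\mathcal E\lesssim\eps^{1/2}\jp{t}^{-1}\mathcal E+\eps^2\jp{t}^{\delta-1}$. Thus $\mathcal E\lesssim\eps\jp{t}^\delta$, and (\ref{georgiev}) gives $[v]_{16,\delta}\lesssim\eps$ on $[0,T]$. By Lemma \ref{outside}, $|v|_{11}\lesssim\eps\jp{t+|x|}^{-1}$ for $|x|\ge t-1$.

In $\mathcal R$, consider the amplitudes of $\Gamma^Iv$ and $\Gamma^Iq$ for $|I|\le10$. They satisfy $|\zeta|\lesssim\eps t^\delta$ and $|\partial_s\zeta|\lesssim\eps t^{2\delta}$. Each term of $(\Box+1)\Gamma^Iv$ is a product of two fields with the same integer mass $b$. By (\ref{amp}),
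\[
\partial_s\zeta[\Gamma^Iv]=\sum_ke^{ik\rho}P_k+O(\eps\rho^{2\delta-1}),\qquad|P_k|+|\partial_sP_k|\lesssim\eps\rho^{6\delta},
\]
where each $k$ equals $-1$ or $-1\pm2b$, and so is nonzero. Integrating by parts from the boundary of $\mathcal R$ gives $|\zeta[\Gamma^Iv]|\lesssim\eps$.

Hence (\ref{boot}) holds with $C\eps$ in place of $\eps^{1/2}$. A continuity argument proves part (1) of Theorem \ref{main}.

\section{Blowup}\label{secblow}

In this section $\lambda\in S$.

\subsection{The unstable direction}
\begin{lemma}\label{cone}
Assume (\ref{large}), and put $\mathbf e=2^{-1/2}(1,\omega/|\omega|)$. Let $\dot\phi=\mathcal L(z)\phi+f$, and write $\phi=\phi^\parallel\mathbf e+\phi^\perp$ with $\phi^\perp\perp\mathbf e$. Then
\begin{align*}
\partial_s|\phi^\parallel|&\ge|\omega||\phi^\parallel|-\delta|\phi|-|f|,\\
\partial_s|\phi^\perp|&\le\delta|\phi|+|f|,\\
\partial_s|\phi|&\le(|\omega|+\delta)|\phi|+|f|.
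\end{align*}
\end{lemma}

\begin{proof}
Write $\mathcal L(z)=\mathcal H(w)+\mathcal G$, where $\mathcal G=\operatorname{diag}(0,E(r))$ is skew-Hermitian and $\mathcal H(w)$ is Hermitian of norm $|w|$. We have $\mathcal H(\omega)\mathbf e=|\omega|\mathbf e$, and $\mathcal H(\omega)\le0$ on $\mathbf e^\perp$. By (\ref{large}), $\|\mathcal H(w-\omega)\|+|\dot{\mathbf e}-\mathcal G\mathbf e|\le\delta$. Now differentiate $\jp{\phi,\mathbf e}$, $|\phi^\perp|^2$ and $|\phi|^2$.
\end{proof}

\subsection{Choice of the data for $u$}
Choose the functions $\chi_\alpha$ of Proposition \ref{shadow}(3) so that all of them, except the one $\chi_\nu$ belonging to $\nu$, equal $1$ on $\operatorname{supp}\chi_\nu$. By Propositions \ref{shadow}(3) and \ref{ode}(3), there are arbitrarily small data for which $z(0,o)\in\mathcal U$. Fix such data. From now on constants may depend on them.

The fields of level $0$ are free, so for them $z_\alpha(s,y)=a_\alpha\chi_\alpha(y)$. For $y\in\operatorname{supp}\chi_\nu$, the states $z(s_0(y),y)$ thus lie in a compact subset of $\mathcal O$, and Proposition \ref{ode}(2) applies. For other $y$ we have $\nu=0$, so $|w|$ is constant. Hence $|u_w|\lesssim\jp{t}^{-1}$ everywhere, and for some finite $K$,
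\begin{equation}\label{Kbound}
\tfrac12(V+V^T)\le K/(1+t).
\end{equation}

\subsection{Growth of $q$}
\begin{proposition}\label{growth}
Equation (\ref{qeq}) has a solution with Schwartz data such that the integral of $|q|^2$ over the spacetime unit ball centered at $(t,0)$ is unbounded as $t\to\infty$.
\end{proposition}

\begin{proof}
We switch on the coupling at a late time $T$. Take a smooth $\vartheta$ with $0\le\vartheta\le1$, equal to $0$ on $[0,1/4]$ and to $1$ on $[1,\infty)$. Put $\vartheta_T=\vartheta((t^2+|x|^2)/T^2)$. Let $q$ solve (\ref{qeq}) with $\vartheta_TV$ in place of $V$, and with the data of the free wave whose limiting amplitude is $a'\chi_\nu$. The vector $a'$ will be chosen bounded uniformly in $T$. Since $|\vartheta_T|_N\lesssim_N1$, Proposition \ref{linear} and (\ref{Kbound}) give
\begin{equation}\label{crude}
[q]_{N,K+1}\lesssim_N1\qquad\text{for all }N.
\end{equation}
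Here and in the next two steps, constants are independent of $T$.

\emph{Step 1: a closed system on the axis $x=0$.} There $\rho=t$ and $t\partial_i=\Omega_{0i}$. Let $\zeta^I=\zeta[\Omega^Iq]$ and $Z_k=\sum_{|I|\le k}|\zeta^I|$, with $Z_{-1}=0$. By (\ref{amp}),
\[
t|q|'_k\lesssim Z_k,\qquad t|\partial\Omega^Iq|\lesssim Z_{|I|}+t^{-1}Z_{|I|+1}.
\]
Combining this with (\ref{commute}), (\ref{amp}) and Proposition \ref{shadow}, we get
\[
\partial_s\zeta^I=\vartheta_T\big(\mathcal L(z)\zeta^I+\mathcal B\zeta^I\big)+O\big(t^\delta Z_{|I|-1}+t^{-1/2}Z_{|I|+2}\big).
\]
The real-linear map $\mathcal B$ is a finite sum of terms $e^{ikt}\mathcal B_k$ with $k\ne0$, $\mathcal B_k=O(t^\delta)$ and $\partial_s\mathcal B_k=O(t^{2\delta})$.

Fix an integer $N\ge8K+30$. For $|I|\le N$ put
\[
\xi^I=t^{-|I|/8}\Big(1-\vartheta_T\sum_k\frac{e^{ikt}}{ikt}\mathcal B_k\Big)\zeta^I.
\]
Amplitudes of order $N+1$ and $N+2$ are $O(t^{K+1})$ by (\ref{crude}). They occur only in the equations with $|I|\ge N-1$. So, for large $t$,
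\begin{equation}\label{jets}
\partial_s\xi^I=\big(\vartheta_T\mathcal L(z)-|I|/8\big)\xi^I+O\big(t^{-1/9}|\xi|+t^{-1}\big).
\end{equation}

\emph{Step 2: an invariant cone.} Near the axis, $q$ is the free wave for $t<T/2$. Thus, at $t=T/2$, we have $\xi^\emptyset=a'+o(1)$ and $\xi^I=o(1)$ for $I\ne\emptyset$, as $T\to\infty$. Since $w$ is bounded, the propagator of $\vartheta_T\mathcal L(z)$ and its inverse are bounded on $T/2\le t\le T$. We can therefore choose a bounded $a'$ so that, at $t=T$,
\[
\xi^\emptyset=\mathbf e+o(1),\qquad\xi^I=o(1)\quad(I\ne\emptyset).
\]
For $t\ge T$, set $\mathsf a=|(\xi^\emptyset)^\parallel|$ and $\mathsf b^2=|(\xi^\emptyset)^\perp|^2+\sum_{I\ne\emptyset}|\xi^I|^2$. Let $T$ be large. As long as $\mathsf a\ge\max(\mathsf b,1/2)$, the total error in (\ref{jets}) is at most $\delta\mathsf a/2$, and Lemma \ref{cone} gives
\[
\partial_s\mathsf a\ge(|\omega|-2\delta)\mathsf a,\qquad\partial_s\mathsf b\le(|\omega|+\delta-1/8)\mathsf b+2\delta\mathsf a.
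\]
Since $5\delta<1/8$, the condition $\mathsf a\ge\max(\mathsf b,1/2)$ persists, and $\mathsf a\ge\frac12(t/T)^{99}$.

\emph{Step 3.} Fix $T$. We have shown that $|q(t,0)|+|\partial_tq(t,0)|\gtrsim t^{98}$ for $t\ge T$. By (\ref{crude}), every derivative of $q$ is $O(t^K)$. If the integrals in the statement were bounded, interpolation on unit balls would give $|q(t,0)|+|\partial_tq(t,0)|\lesssim t$, a contradiction.

Finally, $q$ solves (\ref{qeq}) itself for $t\ge T$. Solving that equation backward from $t=T$ gives the required Schwartz data.
\end{proof}

\subsection{Conclusion}
We use the test function method. Let $\chi$ be the fourth power of a smooth cutoff that equals $1$ on the unit ball centered at $(t,0)$, $t\ge3$, and is supported in the doubled ball. Then $|(\Box+1)\chi|\lesssim\chi^{1/2}$. If $v$ is a global solution of (\ref{veq}), then
\[
\iint(v^2+|q|^2)\chi=\iint v\,(\Box+1)\chi\le\iint v^2\chi+C_*,
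\]
where $C_*$ is an absolute constant. So $\iint|q|^2\chi\le C_*$ for every $t$.

Equation (\ref{qeq}) is linear in $q$. We may thus multiply the solution of Proposition \ref{growth} by an arbitrarily small positive number, and still have $\iint|q|^2\chi>C_*$ for some $t$. This inequality is an open condition on the data, and it forces $v$ to blow up. This proves part (2) of Theorem \ref{main}.

\section{Proof of Proposition \ref{ode}}\label{secode}

The cascade is invariant under $z_\alpha\mapsto e^{ib_\alpha\theta}z_\alpha$ and under $z(s)\mapsto\kappa z(\kappa s)$. A solution with $\nu\ne0$ can therefore be normalized so that $\nu=1$.

\subsection{The motion of $r$}
Write $\operatorname{Av}$ for the average over $[0,s]$. Put $\theta_j=|p_j|s/2$ and $\sigma_j=\sin\theta_j/\theta_j$, with $\sigma_j=1$ if $\theta_j=0$. The matrix in the equation for $A_j$ has square $-|p_j|^2$, so
\begin{equation}\label{average}
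\operatorname{Av}A_j=\sigma_jA_j(s/2),\qquad\operatorname{Av}B_j=\sigma_j\cos\theta_j\,B_j(s/2).
\end{equation}

\begin{lemma}\label{drift}
If $\lambda\notin S$, there is $\eta\in(0,1)$ such that $|r(s)-r(0)|\ge\eta s$ for all $s>0$ and all solutions with $\nu=1$.
\end{lemma}

\begin{proof}
Suppose that the averages of (a)--(e) are all at most $\eta$ in modulus, with $\eta$ small. Put $R^2=1+\sum_j|X_j|^2$ and $\eta'=\eta R^{-2}$.

By (a), $|\tilde\nu-1|\le\eta$, and each $X$ listed there satisfies $|X-\bar X|\le\eta(1+|X|)$. Hence $\operatorname{Re}X^2\ge|X|^2-\eta^2(1+|X|^2)$. Now (b) and (c) give
\[
|X_0|\le3,\qquad|W|\sim|\tilde W|\sim R^2.
\]
By (c) and (d), both $\det A_j$ and $\det B_j$ are of the form
\[
W\tilde W\big(X_j^2+O(\eta'(1+|X_j|))\big).
\]
By (e), $\det\operatorname{Av}A_j=W\tilde W(1+O(\eta'))$ and $\det\operatorname{Av}B_j=O(\eta^2)$.

Take determinants in (\ref{average}). Since $|\sigma_j|\le1$, the first identity forces $|X_j|\ge1/2$. The two identities then give
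\[
\sigma_j^2X_j^2=1+O(\eta'),\qquad\cos\theta_j=O(\eta').
\]
So $\theta_j$ is within $O(\eta')$ of an odd multiple of $\pi/2$, and $X_j=\pm\theta_j(1+O(\eta'))$. Thus
\[
X_j=\tfrac\pi2n_j+O(\eta/R)
\]
with $n_j$ odd. As $|X_0|\le3$, we have $n\in\mathcal N$. Finally, (b) gives $\frac{\pi^2}4G_l(n)=G_l(X)+O(\eta)=O(\eta)$ for all $l$. For small $\eta$ this contradicts (\ref{gap}).
\end{proof}

\begin{lemma}\label{return}
Let $\lambda\in S$. For each $L\ge1$ there is a solution with $\nu=1$, $W>1$, $\ell(0)=0$, $w(0)=0$, $z(0)\in\mathcal O$ and $|z(0)|\le C$, such that $r(s)=L\,r_*(s/L)$. The function $r_*$ does not depend on $L$, has bounded first and second derivatives, and satisfies
\[
r_*(1)=0,\qquad|r_*(\tau)|\gtrsim\min(\tau,|\tau-1|)\quad(\tau\ge0).
\]
\end{lemma}

\begin{proof}
Let $n\in\mathcal N$ be a common zero of the $G_l$. Take $\nu=\tilde\nu=1$, $r(0)=0$, and
\begin{gather*}
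X_j=\tfrac\pi2n_j,\qquad X_*=\sqrt{4-\pi^2/4},\qquad W=\tilde W=1+\textstyle\sum_jX_j^2,\\
Y_j=\tilde Y_j=X_jW,\qquad p_j=\pi|n_j|/L.
\end{gather*}
Let $A_j(L/2)$ and $B_j(L/2)$ be the scalar matrices $WX_j/\sin X_j$ and $WX_j$. Then (a)--(d) vanish, and by (\ref{average}) the terms (e) have average zero over $[0,L]$. The matrices are bounded functions of $s/L$. So $r$ has the stated form, and $r_*(0)=r_*(1)=0$.

The derivative of $r_*$ never vanishes, because $B_0$ is invertible. If $r_*(\tau)=0$ with $\tau>0$, then the average of $A_0$ over $[0,\tau L]$ has determinant $W^2$. This means $|\sin\theta/\theta|=2/\pi$ for $\theta=\pi\tau/2$, which forces $\tau=1$. Finally $|r_*(\tau)|\ge W\tau-C$, since $A_0$ is periodic with mean zero. The lower bound follows.
\end{proof}

\subsection{An adiabatic estimate}
For $\psi=(\ell,w)$, equation (\ref{detector}) reads $\dot\psi=H\psi+(\nu^2,0)$, with $H$ skew-Hermitian. Hence
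\begin{equation}\label{trivial}
|\psi(s)|\le|\psi(0)|+|\nu|^2s.
\end{equation}
Where $r\ne0$, write $E=E(r)$ and define
\[
g=-E^{-1}\one=r/|r|^2,\qquad\omega=w-\nu\ell g.
\]
Here $r$ is regarded as an element of $\mathcal F$ of degree one.

\begin{lemma}\label{adiabatic}
Let $|\nu|\lesssim1$ and $D\ge1$. Suppose that on an interval with left endpoint $a$ there is a function $d(s)\ge1$ such that
\[
|r|\gtrsim d,\qquad|\dot r|\lesssim D|r|/d,\qquad|\ddot r|\lesssim D^2.
\]
Put $h(s)=\ell(a)+\nu^2(s-a)$ and, with suprema and integrals over the interval,
\[
\epsilon_1=\sup\frac1d+\int\frac D{d^2}\,ds,\qquad\epsilon_2=\sup\frac{D(d+|h|)}{d^3}+\int\frac{D^2(d+|h|)}{d^3}\,ds.
\]
If $\epsilon_1\lesssim1$, then throughout the interval
\[
|\ell(s)-h(s)|+\big||\omega(s)|-|\omega(a)|\big|\lesssim\epsilon_1|\omega(a)|+\epsilon_2.
\]
\end{lemma}

\begin{proof}
Both $g$ and $E^{-1}$ are smooth and homogeneous of degree $-1$ in $r$. So they are $O(d^{-1})$, their first derivatives in $s$ are $O(Dd^{-2})$, and their second derivatives are $O(D^2d^{-2})$. Define
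\[
\psi_h=\big(h,\ \nu hg+\nu E^{-1}\partial_s(hg)\big).
\]
The last term is $O(\epsilon_2)$. Using $Eg=-\one$ and $\jp{g,\one}=0$, we compute
\[
\dot\psi_h-H\psi_h-(\nu^2,0)=\Big(|\nu|^2\jp{E^{-1}\partial_s(hg),\one},\ \nu\,\partial_s\big(E^{-1}\partial_s(hg)\big)\Big).
\]
The right side is $O(D^2(d+|h|)d^{-3})$, so its $L^1$ norm is $O(\epsilon_2)$. The difference
\begin{equation}\label{difference}
\Psi=\psi-\psi_h=\big(\ell-h,\ \omega+\nu(\ell-h)g+O(\epsilon_2)\big)
\end{equation}
therefore satisfies $|\Psi(s)|=|\omega(a)|+O(\epsilon_2)$.

The vector $\mathbf n=(1,\nu g)$ lies in the kernel of $H$. Thus $\partial_s\jp{\Psi,\mathbf n}=\jp{\Psi,\dot{\mathbf n}}$, up to an error of $L^1$ norm $O(\epsilon_2)$. Also $\jp{\Psi,\mathbf n}=\ell-h+O(|\Psi|/d)$, and $\ell(a)=h(a)$. Integration gives the bound for $\ell-h$. The bound for $|\omega|$ then follows from (\ref{difference}).
\end{proof}

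\subsection{Proof of (1)}
If $\nu=0$, then $|w|$ is constant. Otherwise normalize $\nu=1$, and let $D=|z(0)|\ge1$. Let $\mathsf v$ be the norm of the constant vector formed by (a)--(d). The terms (e) are $O(D)$, and their derivatives are $O(D^2)$. By Lemma \ref{drift}, for $s\ge a:=2D/\eta$,
\[
|r|\ge\tfrac12s\max(\eta,\mathsf v),\qquad|\dot r|\lesssim\mathsf v+D\lesssim D|r|/s,\qquad|\ddot r|\lesssim D^2.
\]
By (\ref{trivial}), $|w|\lesssim D$ on $[0,a]$, $|\omega(a)|\lesssim D$, and $|\ell|+|h|\lesssim s$ for $s\ge a$. Lemma \ref{adiabatic} applies on $[a,\infty)$ with $d=s$, $\epsilon_1\lesssim1$ and $\epsilon_2\lesssim D$. It gives $|\omega|\lesssim D$. Since $|\ell g|\lesssim1$, we get $|w|\lesssim D$.

\subsection{Proof of (2)}
On a compact subset of $\mathcal O$, $|p_0|$ is bounded below, so $\int_0^sA_0$ is bounded. From (e) and (b),
\begin{equation}\label{escape}
|r(s)|\ge s\max\Big(|\nu W|,\ \big|\nu W-\nu^2-\textstyle\sum_jX_j^2\big|\Big)-C.
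\end{equation}
The maximum is continuous and positive on $\mathcal O$. So Lemma \ref{adiabatic} applies on $[a,\infty)$ for all large $a$, with $D=1$, $d=s$ and $\epsilon_1+\epsilon_2\lesssim1/a$. It follows that $\omega$ is bounded for large $s$, and that $|\omega(s)|$ converges as $s\to\infty$, uniformly on the compact set. By (\ref{trivial}) and (\ref{escape}), $w-\omega$ is also bounded for large $s$. This proves (2).

We record two consequences. The limit of $|\omega|$ is a continuous function of $z(0)\in\mathcal O$. Also, since $\dot\ell$ is bounded, we have, uniformly on compact subsets of $\mathcal O$,
\begin{equation}\label{rotation}
\dot\omega-E(r)\omega=-\nu\,\partial_s(\ell g)=O(1/s).
\end{equation}

\subsection{Proof of (3)}
Take the solutions of Lemma \ref{return}. We claim that, for some $c_0>0$ and all large $L$,
\begin{equation}\label{claim}
\lim_{s\to\infty}|\omega(s)|\ge c_0L.
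\end{equation}
Let $M$ be large and $L\ge M^4$. We use Lemma \ref{adiabatic} with $D=1$ and $d=\min(s,|s-L|)$.

\emph{Before the crossing.} On $[1,L-M]$ we have $|\omega(1)|+\epsilon_1\lesssim1$ and $\epsilon_2\lesssim L/M^2$. Since $|g(L-M)|\lesssim1/M$, it follows that
\[
L^{-1}\psi(L-M)=(1,0)+O(1/M).
\]

\emph{The crossing.} Let $\beta=|r_*'(1)|>0$. For $|\tau|\le M$ we have $r(L+\tau)=\tau r_*'(1)+O(M^2/L)$. By unitarity, $L^{-1}\psi(L+\tau)$ is within $O(1/M)$ of $(l,\ w_0\one+w_1r_*'(1)/\beta)$, where
\[
\dot l=-w_0,\qquad\dot w_0=l-\beta\tau w_1,\qquad\dot w_1=\beta\tau w_0,\qquad(l,w_0,w_1)(-M)=(1,0,0).
\]
This system is solved by $l=|\varphi_1|^2-|\varphi_2|^2$ and $w_1-iw_0=2\bar\varphi_1\varphi_2$, where
\[
i\dot\varphi=\frac12\begin{pmatrix}\beta\tau&1\\1&-\beta\tau\end{pmatrix}\varphi,\qquad\varphi(-M)=(1,0).
\]
The Landau-Zener formula \cite{Ze} states that $|\varphi_1(M)|^2\to P:=e^{-\pi/(2\beta)}$ as $M\to\infty$. Put $c_0=\sqrt{P(1-P)}$. Then
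\[
L^{-1}|\omega(L+M)|\to2c_0\qquad\text{as }M\to\infty,\text{ uniformly in }L\ge M^4.
\]

\emph{After the crossing.} On $[L+M,\infty)$ we have $|h|\le s=L+d$. So $\epsilon_1\lesssim1/M$ and $\epsilon_2\lesssim L/M^2$, and $|\omega|$ changes by $O(L/M)$. This proves (\ref{claim}).

Now rescale by any small $\kappa\le\delta/4$, and choose $L$ with $\kappa c_0L\ge200$. The new initial state lies in $\mathcal O$, has size $O(\kappa)$, and satisfies $\lim|\omega|\ge200$ and $|\nu|^2/|W|\le\kappa$. By (\ref{trivial}) and (\ref{escape}), $|w-\omega|\le|\nu|^2/|W|+O(1/s)$, uniformly for nearby data. The uniform convergence of $|\omega|$ and (\ref{rotation}) now give (\ref{large}) on a small neighborhood $\mathcal U$ of this state. This proves Proposition \ref{ode}, and with it Theorem \ref{main}.

\section{Wave systems in dimension three}\label{secwave}

We now prove Theorem \ref{wave}. Let $\mathcal P$ be the cascade of Section \ref{secsystem}, and consider
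\begin{equation}\label{wavesys}
\Box u=2\mathcal P(\partial_tu),\qquad\Box q=2\mathcal L(\partial_tu)\partial_tq,\qquad\Box v=(\partial_tv)^4+|\partial_tq|^2.
\end{equation}
Here $u$ and $q$ are complex and $v$ is real. Taking real and imaginary parts gives a system of the required form. In this section $\Gamma$ ranges over the translations, the Lorentz fields and the scaling field of $\R^{1+3}$. We write
\[
\varrho=|x|,\qquad\tau=(t+\varrho)/2,\qquad\sigma=t-\varrho,\qquad s=\log\tau.
\]

\subsection{Amplitudes}
The energies $\mathcal E_k=(\sum_{|I|=k}\|\partial\Gamma^Iu\|_{L^2}^2)^{1/2}$ of each level satisfy (\ref{energy}), with $\mu=1$ and $K=0$. The Klainerman-Sobolev inequality \cite{H} states that
\[
\jp{t+\varrho}\jp{\sigma}^{1/2}|\partial\Gamma^Iu|\lesssim\sum_{k\le|I|+2}\mathcal E_k.
\]
Induction on the level gives $\mathcal E_k\lesssim\eps\jp{t}^\kappa$ for any given $k$ and $\kappa>0$, where $\eps\le1$ is a suitable norm of the data. Integrating the pointwise bound inward from $\varrho=\infty$ gives $|u|_2\lesssim\eps\jp{t}^{\delta-1/2}$.

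In the region $\tau\ge2\jp{\sigma}$ put $\zeta=\partial_\sigma(\varrho u)$. Then $|\zeta|\lesssim\eps\tau^\delta\jp{\sigma}^{-1/2}$. The field $2\tau\partial_\tau$ is the sum of the scaling field and the radial boost. Therefore
\[
\varrho\,\partial_tu=\zeta+\tfrac12\partial_\tau(\varrho u)=\zeta+O(|u|_1),\qquad2\partial_\tau\zeta=\varrho\,\Box u+\varrho^{-1}\Delta_{\mathbb S^2}u.
\]
As $\tau/\varrho=1+O(|\sigma|/\tau)$, we obtain $\partial_s\zeta=\mathcal P(\zeta)+O(\eps\tau^{2\delta-1/2})$. Formula (\ref{correction}) now yields, on each outgoing ray, an exact solution $z$ of the cascade with
\[
|\zeta-z|\lesssim\eps\tau^{-1/4},\qquad|z|\lesssim\eps\quad\text{at }\tau=2\jp{\sigma}.
\]
It depends continuously on the ray and on the data.

\subsection{Global existence}
Let $\lambda\notin S$. Proposition \ref{ode}(1) gives $|\partial_tu_w|\lesssim\eps\jp{t}^{-1}$ for $\tau\ge2\jp{\sigma}$. Elsewhere the Klainerman-Sobolev inequality gives the same bound. By (\ref{energy}), the energies of $q$ of order at most $20$ are $O(\eps\jp{t}^\delta)$ when $\eps$ is small. The corresponding energy $\mathcal E$ of $v$ then satisfies
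\[
\partial_t\mathcal E\lesssim\jp{t}^{-3}\mathcal E^4+\eps^2\jp{t}^{2\delta-1}.
\]
Hence $\mathcal E\lesssim\eps\jp{t}^{2\delta}$, and the solution is global.

\subsection{Blowup}
Let $\lambda\in S$. Fix $f\in C_c^\infty(\R)$ with $f'(0)=1$. The radial free wave $a\varrho^{-1}(f(t-\varrho)-f(t+\varrho))$ has limiting amplitude $af'(\sigma)$. For its data, the argument of Proposition \ref{shadow}(3), again at time $1/|a|$, shows that the initial value of $z$ on the ray $\sigma=0$ is $a+O(|a|^{5/4})$. By Brouwer's theorem and continuity, there are arbitrarily small radial data for which the initial value of $z$ lies in $\mathcal U$ for all $\sigma$ in some interval $[0,\sigma_1]$.

Let $\|\cdot\|$ be the norm of $L^2([0,\sigma_1])$. For radial $q$, put $\phi=\partial_\sigma(\varrho q)$ and $\phi^*=\frac12\partial_\tau(\varrho q)$. In the strip $0\le\sigma\le\sigma_1$,
\begin{equation}\label{strip}
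\begin{gathered}
\partial_\tau\phi=2\partial_\sigma\phi^*=\mathcal L(\partial_tu)(\phi+\phi^*),\\
\tau\mathcal L(\partial_tu)=\mathcal L(z)+O(\tau^{-1/4})=O(\tau^\delta).
\end{gathered}
\end{equation}
At a large time $t=T$, prescribe $q=0$ and $\varrho\,\partial_tq=2\phi_T(\sigma)$. Choose $\phi_T\in C_c^\infty((0,\sigma_1))$ with $|\phi_T|\le1$ and $\|\phi_T-\mathbf e(\log T,\cdot)\|\le\delta\sigma_1^{1/2}$, where $\mathbf e$ is the vector of Lemma \ref{cone}. Solving backward gives smooth compactly supported data at $t=0$.

Integrating (\ref{strip}) between $t=T$ and $\tau=T$, we get $\phi=\phi_T+O(T^{\delta-1})$ on $\tau=T$. By finite speed of propagation, $\phi^*=0$ for $\sigma=0$ and $\tau\ge T$. Integration in $\sigma$ then gives $\|\phi^*\|\lesssim\tau^{\delta-1}\|\phi\|$, so that
\[
\|\partial_s\phi-\mathcal L(z)\phi\|\le\delta\|\phi\|\qquad(\tau\ge T).
\]
By Lemma \ref{cone}, $\mathsf a=\|\phi^\parallel\|$ and $\mathsf b=\|\phi^\perp\|$ satisfy
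\[
\partial_s\mathsf a\ge100\,\mathsf a-2\delta(\mathsf a+\mathsf b),\qquad\partial_s\mathsf b\le2\delta(\mathsf a+\mathsf b).
\]
Initially $\mathsf a>\mathsf b$. This persists, and therefore
\begin{equation}\label{wavegrowth}
\|\varrho\,\partial_tq\|=\|\phi+\phi^*\|\gtrsim\tau^{99}.
\end{equation}

Suppose that $v$ is global. Let $\chi=\chi_0(t/R)^4\chi_0(\varrho/R)^4$, where $R\ge1$ and $\chi_0$ is a nonincreasing smooth cutoff equal to $1$ on $[0,1]$. Put $\chi_1=\int_t^\infty\Delta\chi\,dt'$. Then $|\partial_t\chi|+|\chi_1|\lesssim R^{-1}\chi^{1/4}$, and
\[
\iint\big((\partial_tv)^4+|\partial_tq|^2\big)\chi=-\iint\partial_tv\,(\partial_t\chi+\chi_1)-\int_{t=0}(\chi\,\partial_tv+\chi_1v).
\]
Young's inequality gives $\iint|\partial_tq|^2\chi\le CR^3$, uniformly for data of $v$ in the unit ball of $L^1$. By (\ref{wavegrowth}), every nonzero multiple of $q$ violates this bound for some $R$. The violation is an open condition on the data. This proves Theorem \ref{wave}.

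\end{document}
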